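\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vs}{\varsigma}
\newcommand{\esssup}{\operatornamewithlimits{ess\,sup}}
\newcommand{\essinf}{\operatornamewithlimits{ess\,inf}}
\newcommand{\essosc}{\operatornamewithlimits{ess\,osc}}

\title[The exact range of H\"older continuity]{The exact range of local H\"older continuity for a doubly nonlinear parabolic equation}
\author{Claude}
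\date{Autonomous unpublished manuscript}
\keywords{H\"older continuity, doubly nonlinear equation, intrinsic scaling, Liouville theorem, doubling measure}
\subjclass[2020]{Primary 35B65. Secondary 35K65, 35K67, 35B53}

\begin{document}

\begin{abstract}
We determine the exponents $p>1$ and $q>0$ for which all bounded, possibly sign-changing, weak solutions of $\partial_t(|u|^{q-1}u)=\Delta_pu$ are locally H\"older continuous. For the Lebesgue measure in $\R^d$ this happens if and only if $(d-p)_+(p-2)(q+1-p)<p(p-1)^2$. For $d\ge2$, it happens for every doubling measure supporting a Poincar\'e inequality if and only if $(p-2)(q+1-p)\le0$. The proof combines intrinsic scaling with a Liouville theorem, which is obtained from a two-point maximum principle.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the interior continuity of bounded weak solutions of
\begin{equation}\label{equation}
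\frac{\partial(|u|^{q-1}u)}{\partial t}-\nabla\cdot(|\nabla u|^{p-2}\nabla u)=0,\qquad p>1,\quad q>0,
\end{equation}
a standard model of nonlinear filtration. Henriques and Laleoglu \cite{HL} proved that nonnegative solutions are locally H\"older continuous when $p>2$ and $0<q<1$, for any doubling measure on $\R^d$ that supports a Poincar\'e inequality. We remove the sign assumption and find the largest set of exponents for which their theorem is true, namely
\begin{equation}\label{range1}
(p-2)(q+1-p)\le0 .
\end{equation}
Our principal result is that for the Lebesgue measure the exact condition is
\begin{equation}\label{range2}
(d-p)_+(p-2)(q+1-p)<p(p-1)^2 .
\end{equation}

Two time scales are present in \eqref{equation}. On a unit ball, an oscillation of size $k$ evolves in a time of order $k^{q+1-p}$ near the level $u=0$, and in a time of order $k^{2-p}$ near any other level. Under \eqref{range1} these do not move in opposite directions as $k\to0$, and intrinsic scaling applies. In the complementary \emph{mixed range} one of them tends to zero and the other to infinity. A plateau at the slow level may then shrink to a point at the very moment when the rest of the solution reaches the fast level. The problem is to decide when this really occurs.

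In measure spaces, the case $q=p-1$ was treated for nonnegative solutions in \cite{KSU,KLSU}. For the Lebesgue measure, signed solutions were studied by B\"ogelein, Duzaar, Liao and Sch\"atzler \cite{BDL,BDLS,LS}, in the range \eqref{range1}. In the mixed range, H\"older continuity is known when
\begin{equation}\label{massrange}
p>2,\quad q(d-p)\le d(p-1),\qquad\text{or}\qquad \frac{2d}{d+1}\le p<2 .
\end{equation}
With strict inequalities this is due to Gianazza and Jesus (see the account in \cite{CHKL}), to Ciani, Henriques, Savchenko, Skrypnik and Yevgenieva \cite{CHSSY}, and to Skrypnik \cite{Sk}. The work closest to ours is that of Cassanello, Henriques, Kurki Sch\"atzler and Liao \cite{CHKL}. They settle the endpoints of \eqref{massrange} and show, by self-similar constructions, that \eqref{massrange} is optimal for equations with a measurable coefficient $a(x,t)$. For \eqref{equation} itself, their Theorem 1.2 provides explicit discontinuous solutions on the curves where equality holds in \eqref{range2}.

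We prove that solutions of \eqref{equation} are H\"older continuous in the whole region between \eqref{massrange} and those curves, and that continuity fails everywhere beyond them. For instance, let $d=4$. If $p=3$, the known range is $q\le8$ and the exact one is $q<14$. If $p=3/2$, the known range is $q\ge1/2$ and the exact one is $q>1/5$.

Because of the examples in \cite{CHKL}, no argument that uses only structure conditions can reach the new region. We reduce the question to a Liouville theorem for bounded ancient solutions. We first show that the relevant ones are monotone in time. This is in the spirit of B\'enilan and Crandall \cite{BC}, but the proof uses Otto's doubling of the time variable \cite{Otto} and needs no uniqueness theorem. Monotonicity is then improved, step by step, to inequalities of Aronson--B\'enilan and Li--Yau type \cite{AB,LY}, built from self-similar profiles in a fictitious dimension $N>d$. Under \eqref{range2}, a Pohozaev-type identity shows that these inequalities become arbitrarily strong, which forces the gradient to vanish. They are proved in a two-point form that makes sense for discontinuous solutions. For other uses of multi-point maximum principles in Harnack estimates, see \cite{AHS,JL}. The part on general measures adapts the arguments of DiBenedetto and of Chen and DiBenedetto, see \cite[Chapters III and IV]{DiB}.

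Section 2 contains the definitions and the statements. In Section 3 we normalize the equation and derive the energy and logarithmic estimates. Section 4 treats general measures, and Section 5 treats the mixed range and concludes the proof of continuity. The discontinuous solutions are built in Section 6.

\section{Preliminary material and main results}

A Borel measure $\mu$ on $\R^d$, positive and finite on balls, is called \emph{admissible} if it is doubling and supports a weak $(1,p)$-Poincar\'e inequality. That is, for some constants $D_0,P_0,\tau_0\ge1$, all balls $B$ of radius $r$ and all smooth $w$,
\[
\mu(2B)\le D_0\mu(B),\qquad
\frac1{\mu(B)}\int_B|w-w_B|\,d\mu\le P_0r\Big(\frac1{\mu(\tau_0B)}\int_{\tau_0B}|\nabla w|^p\,d\mu\Big)^{\frac1p},
\]
where $w_B$ is the mean value. These conditions are invariant under translations, dilations and multiplication of $\mu$ by constants. The \emph{data} are $p,q,d,D_0,P_0,\tau_0$. The spaces $H^{1,p}$, $H^{1,p}_0$ and $H^{1,p}_{loc}$ are defined by completion, as in \cite{HKM}. By \cite{HK}, there are $\kappa>p$ and $C$, depending on the data, such that
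\begin{equation}\label{sobolev}
\Big(\frac1{\mu(B)}\int_B|w|^\kappa\,d\mu\Big)^{\frac1\kappa}\le Cr\Big(\frac1{\mu(B)}\int_B|\nabla w|^p\,d\mu\Big)^{\frac1p}
\end{equation}
if $w\in H^{1,p}(B;\mu)$ and $w_B=0$. As usual, \eqref{sobolev} follows for $w\in H_0^{1,p}(B;\mu)$. It also follows, with $C$ depending on $\alpha$, if $w$ vanishes on a subset of $B$ of measure at least $\alpha\mu(B)$.

We write $d\nu=d\mu\,dt$, $p'=p/(p-1)$, $\beta(u)=|u|^{q-1}u$, $\A(\xi)=|\xi|^{p-2}\xi$ and
\[
Q(T,r)=B(r)\times(-T,0),\qquad Q_r=Q(r^p,r),\qquad S=\R^d\times(-\infty,0),
\]
where $B(r)$ is centered at the origin.

\begin{definition}
A locally bounded function $u\in L^p_{loc}(t_1,t_2;H^{1,p}_{loc}(U;\mu))$ is a weak solution of \eqref{equation} in $U\times(t_1,t_2)$ if
\[
\iint\big(\A(\nabla u)\cdot\nabla\eta-\beta(u)\,\partial_t\eta\big)\,d\nu=0\qquad\text{for all }\eta\in C_0^\infty(U\times(t_1,t_2)).
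\]
\end{definition}

\begin{theorem}\label{main}
Let $p>1$ and $q>0$. Suppose that either
\begin{itemize}
\item[(i)] $\mu$ is admissible and \eqref{range1} holds, or
\item[(ii)] $\mu$ is the Lebesgue measure and \eqref{range2} holds.
\end{itemize}
Then every locally bounded weak solution of \eqref{equation} has a locally H\"older continuous representative. More precisely, there are $C,\alpha>0$, depending only on the data, such that a solution in $Q(\omega^{q+1-p}R^p,R)$ with $|u|\le\omega$ satisfies
\begin{equation}\label{holder}
\essosc_{Q(\omega^{q+1-p}r^p,r)}u\le C\omega\Big(\frac rR\Big)^\alpha,\qquad 0<r<R .
\end{equation}
\end{theorem}

\begin{theorem}\label{counter}
Let $d\ge2$, let $N\ge d$ be real, and let $d\mu=|x|^{N-d}dx$. If
\begin{equation}\label{range3}
(N-p)_+(p-2)(q+1-p)\ge p(p-1)^2,
\end{equation}
then \eqref{equation} has a bounded nonnegative weak solution in $\R^d\times\R$ whose essential oscillation over $Q_r$ is a positive constant independent of $r$.
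\end{theorem}

These measures are admissible \cite[Chapters 1 and 15]{HKM}, and every pair $(p,q)$ in the mixed range satisfies \eqref{range3} for large $N$. Taking $N=d$ or $N$ large, and letting $R\to\infty$ in \eqref{holder}, we obtain the following.

\begin{corollary}
For the Lebesgue measure, each of the following is equivalent to \eqref{range2}: all bounded weak solutions are locally H\"older continuous; all of them are continuous; all bounded weak solutions in $S$ are constant. If $d\ge2$, each of these properties holds for every admissible measure if and only if \eqref{range1} holds.
\end{corollary}

\begin{remark}
The theorem of \cite{HL} is contained in case (i). In the mixed range our constants come from a compactness argument and are not explicit, and we make no positive claim there for measures other than the Lebesgue measure.
\end{remark}

We end the section with the form of the theorem on sums \cite[Theorem 3.2]{CIL} that we need. Recall that $(\zeta,X)\in\overline J^{2,+}w(P)$ means that $(w(P),\zeta,X)$ is a limit of values, gradients and Hessians of smooth functions touching $w$ from above at points tending to $P$. The set $\overline J^{2,-}w(P)$ is defined by touching from below.

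\begin{lemma}\label{sums}
Let $w_1$ and $-w_2$ be upper semicontinuous on open subsets of $\R^{d+1}$, and let $w_1(P)-w_2(P')-\Psi(P-P')$ have a local maximum at $(P_1,P_2)$. Suppose that $\Psi$ is $C^2$ near $P_1-P_2$, with gradient $\zeta$ and Hessian $Z$ at that point. For every $\eps>0$ there are symmetric matrices $X_1,X_2$, bounded in terms of $\eps$ and $|Z|$, such that $(\zeta,X_1)\in\overline J^{2,+}w_1(P_1)$, $(\zeta,X_2)\in\overline J^{2,-}w_2(P_2)$ and
\[
\alpha_1^2X_1-\alpha_2^2X_2\le(\alpha_1-\alpha_2)^2(Z+2\eps Z^2)\qquad\text{for all }\alpha_1,\alpha_2\in\R .
\]
\end{lemma}

\section{Normalizing the equation and deriving the energy and logarithmic estimates}

For $z\in\R$ let $b_z(s)=c_z|s-z|^{q-1}$, where $c_z$ is chosen so that $\int_0^1b_z=1$, and let $b_\infty=1$. These functions form a compact subset of $L^1(0,1)$. A \emph{normalized solution} with coefficient $b=b_z$ is a weak solution of
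\[
\partial_t\gamma(v)=\nabla\cdot\A(\nabla v),\qquad 0\le v\le1,\qquad\text{where }\gamma(s)=\int_0^sb .
\]
Its reflection $1-v$ is a normalized solution with coefficient $b_{1-z}$. If $u$ solves \eqref{equation} and takes values in a compact interval $I$, then
\begin{equation}\label{normalize}
v(x,t)=\frac{u(Rx,\Theta(I)R^pt)-\min I}{|I|},\qquad \Theta(I)=|\beta(I)|\,|I|^{1-p},
\end{equation}
is a normalized solution for the dilated measure.

The integral of $|s-z|^{q-1}$ over an interval $I$ is comparable to $|I|(|I|+\operatorname{dist}(z,I))^{q-1}$. Hence, uniformly in $z$,
\begin{equation}\label{bdoubling}
c\Big(\frac{|I|}{|J|}\Big)^{\max\{q,1\}}\le\frac{\int_Ib}{\int_Jb}\le C\Big(\frac{|I|}{|J|}\Big)^{\min\{q,1\}}\qquad\text{for intervals }I\subset J .
\end{equation}
The intrinsic time attached to the level $k\in(0,1]$ is
\begin{equation}\label{theta}
\theta(k)=\gamma(k)k^{1-p}\simeq k^{2-p}\Big(\frac{k+|z|}{1+|z|}\Big)^{q-1},\qquad\theta(1)=1,
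\end{equation}
where the last factor is $1$ if $z=\infty$.

All our test functions are justified by the next lemma, a version of the chain rule of Alt and Luckhaus \cite{AL}; see also \cite{Otto}.

\begin{lemma}\label{chain}
Let $0\le v\le1$ belong to $L^p_{loc}(H^{1,p}_{loc})$, and let $\partial_t\gamma(v)=\nabla\cdot\mathcal F$ weakly, with $\mathcal F\in L^{p'}_{loc}$. Then
\begin{equation}\label{chainrule}
\iint\mathcal F\cdot\nabla\big[\phi(v,x,t)\big]\,d\nu=\iint\int_0^vb(s)\,\partial_t\phi(s,x,t)\,ds\,d\nu
\end{equation}
for every $\phi\in C^1$ with compact support in $(x,t)$. For $\eta\in C_0^\infty$, it also holds for $\phi=\Phi(s)\eta$ with $\Phi$ continuous and piecewise $C^1$, and for $\phi=\Phi(s,w(x))\eta$ with $\Phi\in C^1$ and $w\in H^{1,p}_{loc}\cap L^\infty$. The lower limit $0$ can be replaced by any bounded function of $x$.
\end{lemma}

\begin{proof}
Let $\phi=\Phi(s)\eta$ with $\Phi$ nondecreasing and $\eta\ge0$, and let $G'=b\Phi$. Then $G(s')-G(s)\ge(\gamma(s')-\gamma(s))\Phi(s)$. Test the equation with $\frac1h\int_{t-h}^t\Phi(v)\eta\,d\tau$, move the difference quotient onto $\gamma(v)$, and use this inequality. The limits $h\downarrow0$ and $h\uparrow0$ give the two opposite inequalities in \eqref{chainrule}. Linearity removes the sign conditions. Sums of products are dense in $C^1$, and $w$ can be approximated by smooth functions. Changing the lower limit adds the integral of a time derivative, which is zero.
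\end{proof}

From now on $v$ is a normalized solution. By the lemma, the integrals differentiated below have absolutely continuous representatives in $t$, which we always use. Let $J_k(v)=\int_v^1b(s)(k-s)_+\,ds$, and let $\vp\ge0$ be smooth with compact support in space. The choice $\Phi=(k-s)_+$ and Young's inequality give the energy estimate
\begin{equation}\label{energy}
\begin{split}
\frac d{dt}\int J_k(v)\vp^p\,d\mu&+\frac12\int|\nabla(v-k)_-|^p\vp^p\,d\mu\\
&\le C\int(v-k)_-^p|\nabla\vp|^p\,d\mu+\int J_k(v)\,\partial_t\vp^p\,d\mu .
\end{split}
\end{equation}
For $k=1$ this is a uniform local bound for $\nabla v$ in $L^p$, valid up to the top of the cylinder.

For $M\ge16$ and $0<k\le1/M$, put
\[
\Gamma_k(v)=\int_v^1b(s)\big((s+k)^{1-p}-(Mk)^{1-p}\big)_+\,ds,\qquad\psi_k(v)=\ln^+\frac{Mk}{v+k}.
\]
Both vanish for $v\ge Mk$. If $\vp$ does not depend on time, the same computation gives the logarithmic estimate
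\begin{equation}\label{log}
\frac d{dt}\int\Gamma_k(v)\vp^p\,d\mu+\frac{p-1}2\int|\nabla\psi_k(v)|^p\vp^p\,d\mu\le C\int|\nabla\vp|^p\,d\mu .
\end{equation}
Splitting the integral at the points $2^jk$ and using \eqref{bdoubling}, we find
\begin{equation}\label{Gamma}
c\ln M\inf_{[k,Mk]}\theta\le\Gamma_k(k)\le\Gamma_k(0)\le C\ln M\sup_{[k,Mk]}\theta .
\end{equation}
Moreover, for fixed $M$ and $v$,
\begin{equation}\label{ratio}
\Gamma_k(v)/\Gamma_k(0)\quad\text{is nondecreasing in }k .
\end{equation}
Indeed, the integrand is $k^{1-p}b(s)h(s/k)$ with $h(s)=((1+s)^{1-p}-M^{1-p})_+$, and $-sh'(s)/h(s)$ increases on $(0,M-1)$. So for $k'<k$ the quotient $h(s/k')/h(s/k)$ is nonincreasing in $s$, which gives \eqref{ratio}.

Next comes the De Giorgi lemma.

\begin{lemma}\label{DG}
Given $\lambda\in(0,1)$ and $L\ge1$, there is $\eps(\lambda,L)\in(0,1)$, depending also on the data, with the following property. Let $v$ be a normalized solution in $Q=Q(T,r)$, let $k\in(0,1]$, and suppose that
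\[
T\le L\theta(k)r^p,\qquad\nu(\{v<k\}\cap Q)\le\eps(\lambda,L)\,\nu(Q).
\]
\begin{itemize}
\item[(a)] If $T\ge\theta(k)r^p/L$, then $v\ge\lambda k$ a.e.\ in $Q(T/2,r/2)$.
\item[(b)] If $v\ge k$ a.e.\ in $B(r)\times(-T,t')$ for some $t'>-T$, then $v\ge\lambda k$ a.e.\ in $Q(T,r/2)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may take $r=1$ and $\mu(B(1))=1$. Let $k_n=k(\lambda+(1-\lambda)2^{-n})$ and $r_n=\frac12+2^{-n-1}$. Let $T_n=Tr_n$ in case (a) and $T_n=T$ in case (b). Put $A_n=\{v<k_n\}\cap Q(T_n,r_n)$ and $Y_n=\nu(A_n)/T$, and denote the time slices by $A_n(t)$. We have $J_{k_n}(v)\le k^p\theta(k)$, and \eqref{bdoubling} gives $J_{k_n}(v)\ge C^{-n-1}k^p\theta(k)$ where $v<k_{n+1}$. Use \eqref{energy} with the usual cutoff functions $\vp_n$, independent of time in case (b). This yields
\[
k^p\theta(k)\esssup_t\mu(A_{n+1}(t))+\iint|\nabla((v-k_n)_-\vp_n)|^p\,d\nu\le C^{n+1}k^pTY_n ,
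\]
with $C$ depending on $\lambda$, $L$ and the data. Thus $\mu(A_{n+1}(t))\le C^{n+1}Y_n$ and, by \eqref{sobolev}, $\int\mu(A_{n+1}(t))^{p/\kappa}dt\le C^{n+1}TY_n$. Therefore $Y_{n+1}\le C^{n+1}Y_n^{2-p/\kappa}$, and $Y_n\to0$ if $Y_0$ is small.
\end{proof}

Applying (a) to $v_j$ and to $1-v_j$, with $\lambda$ close to $1$, we get:

\begin{corollary}\label{flat}
If normalized solutions $v_j$ in $Q_1$ converge in measure to a constant, then $\essosc_{Q_{1/2}}v_j\to0$.
\end{corollary}

\section{Continuity analysis in measure spaces}

We say that $b$ is \emph{slow} with constant $C_0\ge1$ if $\theta(k)\le C_0\theta(k')$ whenever $0<k'\le k\le1$. We say that it is \emph{fast} if instead $\theta(k')\le C_0\theta(k)$. The logarithmic slope of the right-hand side of \eqref{theta} lies between $2-p$ and $q+1-p$. So under \eqref{range1} either all the $b_z$ are slow or all are fast, with $C_0=C_0(p,q)$. For arbitrary exponents and $z\ne0$, the coefficient $b_z$ is slow if $p\ge2$ and fast if $p\le2$, but $C_0$ then depends on $z$.

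\begin{proposition}\label{sametype}
Let $\mu$ be admissible, and let $b_z$ and $b_{1-z}$ be both slow or both fast. There are $\delta,\sigma\in(0,1)$, depending only on $C_0$ and the data, such that every normalized solution in $Q_1$ with coefficient $b_z$ satisfies
\begin{equation}\label{reduction}
\essosc_{Q_\delta}v\le\sigma .
\end{equation}
\end{proposition}

The proof takes up this section. After a dilation, $v$ is defined in $Q(T_0+2,4)$, where $T_0\ge1$ is to be chosen. We must show that $v\ge c$ or $v\le1-c$ in a cylinder $Q_c$.

Fix $\vp_1\in C_0^\infty(B(2))$ with $0\le\vp_1\le1$ and $\vp_1=1$ on $B(1)$, and let $\vp_2(x)=\vp_1(x/2)$. Normalize $\mu$ so that $\int\vp_1^p\,d\mu=1$, and set
\[
m(t)=\int\gamma(v(x,t))\vp_1^p\,d\mu .
\]
Reflection changes $m$ into $1-m$. For $\alpha\in(0,1)$, use \eqref{bdoubling} to choose $k_0(\alpha)$, independent of $z$, with $\gamma(k_0(\alpha))\le\alpha/2$. For a.e.\ $t$ with $m(t)\ge\alpha$ we have
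\begin{equation}\label{mass}
\int_{\{v(\cdot,t)\ge k_0(\alpha)\}}\vp_1^p\,d\mu\ge\frac\alpha2 .
\end{equation}
If $Mk\le k_0(\alpha)$, then $\psi_k(v)$ vanishes on this set, whereas $\psi_k(v)\ge\ln(M/2)$ where $v<k$. Hence \eqref{log} and \eqref{sobolev} on $B(2)$ give, at such times,
\begin{equation}\label{star}
\frac d{dt}\int\Gamma_k(v)\vp_2^p\,d\mu+c(\alpha)(\ln M)^p\,\mu\big(\{v(\cdot,t)<k\}\cap B(1)\big)\le C .
\end{equation}

\subsection{Reduction of the oscillation in the slow case}

Here $\theta\ge1/C_0$, both for $v$ and for $1-v$. By Lemma \ref{DG}(a), applied to $1-v$ with $k=\lambda=1/2$, there is $\alpha_0\in(0,1)$ such that
\begin{equation}\label{alt}
\int_{t_0-1}^{t_0}m\,dt\le\alpha_0
\end{equation}
implies $v\le3/4$ in $B(1/2)\times(t_0-\frac12,t_0)$.

\smallskip
\noindent{\bf The first alternative.} Suppose that \eqref{alt} holds for some $t_0\in[-T_0,0]$. Apply \eqref{log} to $w=1-v$, with $Mk=1/4$ and a cutoff function between $B(1/4)$ and $B(1/2)$. Since $\Gamma_k(w)$ vanishes initially, \eqref{Gamma} gives
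\[
\mu\big(\{w(\cdot,t)<k\}\cap B(1/4)\big)\le\frac{CT_0}{\ln M}\qquad\text{for a.e. }t\in(t_0-\tfrac12,0).
\]
The number $L=4^pC_0(T_0+1)$ does not depend on $M$. So Lemma \ref{DG}(b) applies when $M$ is large in terms of $T_0$, and $v\le1-k/2$ in $Q(1/2,1/8)$.

\smallskip
\noindent{\bf The second alternative.} Suppose that \eqref{alt} fails for all $t_0\in[-T_0,0]$. For each $t\in(-T_0,0)$, inequality \eqref{mass} then holds with $\alpha=\alpha_0$ on a set of times of positive measure in $(t-1,t)$. Take $Mk=k_0(\alpha_0)$. Since $\Gamma_k(0)-\Gamma_k(v)\le k^{1-p}\gamma(v)$, estimates \eqref{log} and \eqref{Gamma} show that
\[
k^{1-p}m(t)\ge\int\big(\Gamma_k(0)-\Gamma_k(v(x,t))\big)\vp_1^p\,d\mu\ge\frac{\alpha_0}2\Gamma_k(0)-C\ge1
\]
for a large $M$. Thus $m\ge\alpha_1$ on $(-T_0,0)$, with $\alpha_1>0$ independent of $T_0$.

Now choose $M$ anew, put $k=k_0(\alpha_1)/M$, and fix $T_0=k^{1-p}\ge\theta(k)$. Integrating \eqref{star} over $(-\theta(k),0)$ and using \eqref{Gamma}, we get
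\[
\nu\big(\{v<k\}\cap Q(\theta(k),1)\big)\le C(\ln M)^{1-p}\theta(k).
\]
For large $M$, Lemma \ref{DG}(a) gives $v\ge k/2$ in $Q(\theta(k)/2,1/2)$. This settles the slow case.

\subsection{Reduction of the oscillation in the fast case}

The equation and \eqref{energy} give $|m(t)-m(t')|\le C|t-t'|^{1/p}$ on $(-1,0)$. After a reflection, if necessary, $m\ge1/4$ on $(-t_*,0)$, where $t_*\in(0,1)$ depends on the data. Put
\[
T(k)=t_*\theta(k)/C_0\le t_*,\qquad\eps_0=\eps(1/2,C_0/t_*),\qquad k_j=M^{-j}k_0(1/4).
\]
Call $k$ \emph{good} if $\{v<k\}$ fills at most the fraction $\eps_0$ of $Q(T(k),1)$. In that case $v\ge k/2$ in $Q(T(k)/2,1/2)$ by Lemma \ref{DG}(a). It suffices to find a good $k_j$, with $M$ and $j$ bounded in terms of $C_0$ and the data.

Let $y_k(t)=\Gamma_k(0)^{-1}\int\Gamma_k(v)\vp_2^p\,d\mu$, so that $0\le y_k\le C$. Suppose that $j\ge1$ and that $k_j$ is not good. For $-\eps_0T(k_j)/2\le t<0$ and large $M$, \eqref{star} and \eqref{Gamma} give
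\begin{equation}\label{drop}
y_{k_j}(-T(k_j))-y_{k_j}(t)\ge\frac{(c(\ln M)^p-C)T(k_j)}{\Gamma_{k_j}(0)}\ge c(\ln M)^{p-1}\frac{\theta(k_j)}{\theta(k_{j-1})}.
\end{equation}
The left-hand side is bounded. We can therefore fix $M$ so large that \eqref{drop} forces $T(k_j)\le\eps_0T(k_{j-1})/2$. By \eqref{bdoubling}, the right-hand side is then at least a constant $c_1>0$.

If neither $k_j$ nor $k_{j+1}$ is good, we may take $t=-T(k_{j+1})$ in \eqref{drop}. Together with \eqref{ratio}, this gives
\[
y_{k_{j+1}}(-T(k_{j+1}))\le y_{k_j}(-T(k_j))-c_1 .
\]
This can happen at most $C/c_1$ times in succession, and Proposition \ref{sametype} is proved. \qed

\section{Continuity analysis in the mixed range}

In Subsections \ref{s:ancient}--\ref{s:profiles}, $\mu$ is the Lebesgue measure and $(p-2)(q+1-p)>0$. The goal is the following Liouville theorem.

\begin{theorem}\label{liouville}
If \eqref{range2} holds, every normalized solution in $S$ is constant.
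\end{theorem}

\subsection{Ancient solutions}\label{s:ancient}

\begin{lemma}\label{compact}
Let $v_j$ be normalized solutions in $Q_{R_j}$, with $R_j\to\infty$. A subsequence converges a.e.\ to a normalized solution in $S$.
\end{lemma}

\begin{proof}
We may assume that the coefficients converge in $L^1(0,1)$. By \eqref{energy}, $\nabla v_j$ is locally bounded in $L^p$. By \eqref{bdoubling}, the $\gamma_j$ and their inverses are uniformly H\"older continuous. So the functions $\gamma_j(v_j)$ are uniformly close in $L^1_{loc}$ to their spatial mollifications, and these are equicontinuous by the equation. Along a subsequence, therefore, $v_j\to v$ a.e., $\nabla v_j\rightharpoonup\nabla v$ and $\A(\nabla v_j)\rightharpoonup\mathcal F$, with $\partial_t\gamma(v)=\nabla\cdot\mathcal F$. Formula \eqref{chainrule} with $\phi=s\eta$, written for $v_j$ and for $v$, shows that $\iint\A(\nabla v_j)\cdot\nabla v_j\,\eta\to\iint\mathcal F\cdot\nabla v\,\eta$. Minty's monotonicity argument gives $\mathcal F=\A(\nabla v)$.
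\end{proof}

Suppose that $v$ is a nonconstant normalized solution in $S$. Normalizing again as in \eqref{normalize}, we may assume that $\essinf_Sv=0$ and $\esssup_Sv=1$. If $z\notin\{0,1\}$, Proposition \ref{sametype} gives $\essosc_{Q_{\delta R}}v\le\sigma<1$ for all $R$, which is absurd. After a reflection we are left with
\begin{equation}\label{b}
b(s)=q|s|^{q-1}\quad\text{if }p>2,\qquad b(s)=q|1-s|^{q-1}\quad\text{if }p<2 .
\end{equation}
Here $q>1$ in the first case and $q<1$ in the second. In both cases $b$ is continuous on $(-\infty,1)$, and on $(0,1)$ we have
\begin{equation}\label{bprop}
(\ln b)'\ge|q-1|>0,\qquad b(s)\ge qs^q .
\end{equation}
Until Theorem \ref{liouville} is proved, $v$ is a normalized solution in $S$ with coefficient \eqref{b}. We denote by $v^*$ and $v_*$ its essential upper and lower limits. They are upper and lower semicontinuous, and $v_*\le v\le v^*$ a.e.

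\subsection{Monotonicity in time}

\begin{lemma}\label{monotone}
The function $v$ is nonincreasing in time.
\end{lemma}

\begin{proof}
Let $f=\sqrt{v+K}$ and $\tilde b(s)=b(s^2-K)(2s)^{2-p}$. By \eqref{bprop}, we can fix $K\ge1$ so that $(\ln\tilde b)'\ge1$ on $(\sqrt K,\sqrt{K+1})$. Testing with $(2f)^{1-p}H(f)\eta$ in \eqref{chainrule}, we obtain
\begin{equation}\label{feq}
\iint\Big(\A(\nabla f)\cdot\nabla(H(f)\eta)-(p-1)\frac{|\nabla f|^p}fH(f)\eta\Big)=\iint\partial_t\eta\int^f\tilde bH\,ds .
\end{equation}
Here $H$ may depend on $x$, as allowed by Lemma \ref{chain}.

Write $f_1=f(x,t)$, $f_2=f(x,\tau)$, $\xi_i=\nabla f_i$ and $\rho=(f_1-f_2)_+\le1$. Let $l\ge p+1$, and let $\eta(x,t,\tau)\ge0$ be a test function. Use \eqref{feq} in the variable $t$ with $H(s)=(s-f_2)_+^l$, and in the variable $\tau$ with $H(s)=-(f_1-s)_+^l$. Integrating in the remaining time variable and adding, we get
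\begin{equation}\label{twotime}
\begin{split}
\iiint\Big[(\A(\xi_1)-\A(\xi_2))\cdot\nabla(\rho^l\eta)&+(p-1)\rho^l\eta\Big(\frac{|\xi_2|^p}{f_2}-\frac{|\xi_1|^p}{f_1}\Big)\Big]\\
&=\iiint(G_1\partial_t\eta+G_2\partial_\tau\eta),
\end{split}
\end{equation}
where
\[
G_1=\int_0^\rho\tilde b(f_2+s)s^l\,ds,\qquad G_2=\int_0^\rho\tilde b(f_1-s)s^l\,ds .
\]

Put $\Sigma=|\xi_1|+|\xi_2|$. Where $\rho>0$, the integrand on the left is at least
\[
\eta\rho^{l-1}\big(cl\,\Sigma^{p-2}|\xi_1-\xi_2|^2-C\rho\Sigma^{p-1}|\xi_1-\xi_2|+c\rho^2\Sigma^p\big)-C\rho^l\Sigma^{p-1}|\nabla\eta|,
\]
with $c,C$ independent of $l$. The term $c\rho^2\Sigma^p$ comes from $1/f_2-1/f_1\ge c\rho$. For $l\ge l_0(p,q)$, the bracket is at least $\frac c2\rho^2\Sigma^p$. By Young's inequality, the whole expression is then at least $-C\rho^{l+1-p}|\nabla\eta|^p\eta^{1-p}$.

On the right, $G_1\le C\rho^l$ because $\tilde b$ is integrable, and
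\[
G_1-G_2=\int_{\rho/2}^\rho\big(\tilde b(f_2+s)-\tilde b(f_1-s)\big)\big(s^l-(\rho-s)^l\big)\,ds\ge c_l\,\rho^{l+2+q}.
\]
Indeed, the first factor is nonnegative, and for $s\ge3\rho/4$ it is at least $c\rho\,\tilde b(f_2+s)\ge c\rho^{1+q}$.

Take $\eta=\chi(x,t)^p\eta_0(t-\tau)$ with $0\le\eta_0\in C_0^\infty(0,\infty)$. Let $I(h)=\iint(G_1-G_2)\chi^p\,dx\,dt$, evaluated at $\tau=t-h$. This function is continuous and $I(0)=0$. By \eqref{twotime}, in the sense of distributions on $h>0$,
\[
I'(h)\le C\iint\rho^{l+1-p}\big(|\nabla\chi|^p+(\partial_t\chi^p)_+\big)\,dx\,dt .
\]
Only the positive part of $\partial_t\chi^p$ appears. So, by approximation, $\chi$ may be a cutoff function between $Q_R$ and $Q_{2R}$ that does not vanish at $t=0$. Fix $h_0>0$ and put $\mathcal E_l(R)=\sup_{0<h\le h_0}\iint_{Q_R}\rho^l\,dx\,dt$. We have shown that
\[
\mathcal E_{l+2+q}(R)\le C_l\,h_0R^{-p}\,\mathcal E_{l+1-p}(2R)\qquad(l\ge l_0).
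\]
Iterate this $j$ times, where $jp>d+p$. For some $l$ we get $\mathcal E_l(R)\le CR^{d+p-jp}$, with $C$ independent of $R$. Letting $R\to\infty$ gives $\rho=0$.
\end{proof}

The next lemma stands in for the continuity of $v$, which is not yet known.

\begin{lemma}\label{diagonal}
For every $\eps>0$ there is $c>0$ such that $v^*(x,t)\le v_*(y,\tau)+\eps$ whenever $\tau<t<0$ and $|x-y|^p\le c(t-\tau)$.
\end{lemma}

\begin{proof}
Suppose not. Translations and the dilations $(x,t)\mapsto(Rx,R^pt)$ produce solutions $v_j$ with
\[
v_j^*(x_j,t_j)>(v_j)_*(0,\tau_j)+\eps,\qquad|x_j|<\tfrac12,\qquad t_j-\tau_j\ge j^2 .
\]
The function $t\mapsto\int v_je^{-|x|}dx$ is bounded and nonincreasing. So it oscillates by at most $C/j$ on some interval of length $j$ compactly contained in $(\tau_j,t_j)$. Translate time so that this interval is $(-j,0)$.

By Lemma \ref{compact}, a subsequence converges to a solution in $S$ that is nonincreasing in time and has constant weighted integral. This limit does not depend on $t$. It is a bounded entire $p$-harmonic function, hence a constant \cite[Chapter 6]{HKM}. By Corollary \ref{flat}, $\essosc_{Q_{1/2}}v_j\to0$. But monotonicity gives $v_j^*(x_j,t_j)\le\esssup_{Q_{1/2}}v_j$ and $(v_j)_*(0,\tau_j)\ge\essinf_{Q_{1/2}}v_j$, a contradiction.
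\end{proof}

\subsection{A two-point maximum principle}

A \emph{gauge} is a $C^1$ function $g$ on a neighborhood of $[0,1]$ such that $g'$ is positive and absolutely continuous, and
\begin{equation}\label{gauge}
(p-1)\frac{g''}{(g')^2}-\frac1p\,b\,(g')^{p-2}=E(g)\quad\text{a.e.}
\end{equation}
for a continuous function $E$. Define $A\ge0$ by $A(g)=b\,(g')^{p-2}$, and put $\HH\psi=\partial_t\psi+\frac1p|\nabla\psi|^p$. If $\psi$ is smooth, $\nabla\psi\ne0$ and $w=g^{-1}(\psi)$, then $\gamma(w)$ and $\A(\nabla w)$ belong to $W^{1,1}_{loc}$, and
\begin{equation}\label{change}
g'(w)^{p-1}\big(\partial_t\gamma(w)-\Delta_pw\big)=A(\psi)\HH\psi-\Delta_p\psi+E(\psi)|\nabla\psi|^p\quad\text{a.e.}
\end{equation}

\begin{lemma}\label{viscosity}
Let $g$ be a gauge, and let $\psi$ be smooth near $P_0\in S$, with $\nabla\psi(P_0)\ne0$.
\begin{itemize}
\item[(a)] If $\psi$ touches $g(v^*)$ from above at $P_0$ and $\HH\psi(P_0)>0$, then $\Delta_p\psi\ge E(\psi)|\nabla\psi|^p$ at $P_0$.
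\item[(b)] If $\psi$ touches $g(v_*)$ from below at $P_0$ and $v_*(P_0)<1$, then $\Delta_p\psi\le E(\psi)|\nabla\psi|^p+A(\psi)\HH\psi$ at $P_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that (a) fails, and let $w=g^{-1}(\psi+|P-P_0|^4-h)$. Choose a small ball $U$ about $P_0$, and then a small $h>0$. By \eqref{change}, $\partial_t\gamma(w)\ge\Delta_pw$ in $U$. The set $U_+=U\cap\{v>w\}$ has positive measure and, up to a null set, is compactly contained in $U$.

Let $H_\eps(s)=H(s/\eps)$, where $H$ is smooth and nondecreasing, $H=0$ on $(-\infty,0]$ and $H=1$ on $[1,\infty)$. Use \eqref{chainrule} with $\phi=e^{-t}H_\eps(s-w)$, multiplied by a cutoff function equal to $1$ near $U_+$, and with a constant lower limit below $w$. Test the inequality for $w$ with $e^{-t}H_\eps(v-w)$. Subtracting and using the monotonicity of $\A$, we obtain
\[
\iint_{U_+}e^{-t}\int_w^vb(s)H_\eps(s-w)\,ds\le\iint_{U_+}e^{-t}\partial_tw\int_w^v\big(b(w)-b(s)\big)H_\eps'(s-w)\,ds .
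\]
Since $\nabla w\ne0$ on $\overline U$, the image under $w$ of the Lebesgue measure on $U$ has bounded density. The right-hand side therefore tends to zero with $\eps$, by continuity of translations in $L^1_{loc}$. The left-hand side tends to $\iint_{U_+}e^{-t}(\gamma(v)-\gamma(w))>0$, a contradiction.

In case (b), $A$ is continuous near $\psi(P_0)$. If the conclusion fails, then $g^{-1}(\psi-|P-P_0|^4+h)$ is a subsolution near $P_0$, and the same argument applies with the signs reversed.
\end{proof}

The Hopf--Lax function
\[
D(x,t)=\frac{|x|^{p'}}{p'\,t^{p'-1}},\qquad t>0,
\]
is homogeneous of degree one and is invariant under $(x,t)\mapsto(Rx,R^pt)$. For $x\ne0$ it satisfies
\begin{equation}\label{D}
\HH D=0,\qquad\Delta_pD=\frac dt=\frac{d\,|\nabla D|^p}{p'D}.
\end{equation}
We call a gauge \emph{valid} if
\begin{equation}\label{valid}
g(v^*(x,t))-g(v_*(y,\tau))\le D(x-y,t-\tau)\qquad\text{for all }x,y\text{ and }\tau<t<0 .
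\end{equation}
This is the integrated form of $\HH(g(v))\le0$.

\begin{lemma}\label{twopoint}
A gauge $g$ is valid in each of the following cases.
\begin{itemize}
\item[(a)] $E$ is strictly increasing.
\item[(b)] $g<0$ and $E(f)=N/(p'f)$ for some $N>d$, and $g'\le\Lambda\tilde g'$ on $[0,1]$ for some valid gauge $\tilde g$ and some $\Lambda<N/d$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $g$ is not valid. Then there is $m_0>0$ such that, for all $K>1$ close to $1$, the function
\[
\Phi_K=g(v^*(x,t))-g(v_*(y,\tau))-KD(x-y,t-\tau)
\]
has supremum $m_K\ge2m_0$. By Lemma \ref{diagonal}, wherever $\Phi_K\ge m_0$ we have
\begin{equation}\label{nondeg}
c\le D(x-y,t-\tau)\le C,\qquad v_*(y,\tau)\le1-c,
\end{equation}
with constants independent of $K$.

Fix $K$, and for large $j$ take a pair of points where $\Phi_K>m_K-1/j$. By a translation and a dilation, move $(y,\tau)$ to the origin and $(x,t)$ to $P_j=(x_j,1)$. The rescaled solution, still called $v$, is defined for $t<T_j$ with $T_j>1$, and $c\le|x_j|\le C$. Maximize
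\[
\Phi_K(P,P')-|P-P_j|^4-|P'|^4-\frac{T_j-1}{j(T_j-t)}
\]
over $P=(x,t)$ and $P'$ with $|P-P_j|\le\frac14$, $|P'|\le\frac14$ and $t<T_j$. The maximum is attained, and at a maximum point
\[
|P-P_j|^4+|P'|^4\le2/j,\qquad\Phi_K\ge m_K-2/j .
\]
For large $j$ this point is interior, \eqref{nondeg} holds, and the first two derivatives of the quartic terms are $o(1)$. Also $P-P'$ stays in a compact set on which $D$ is smooth and $\nabla D\ne0$. Put $f_1=g(v^*(P))$, $f_2=g(v_*(P'))$ and $\xi=K\nabla D(P-P')$.

Apply Lemma \ref{sums} with $\Psi=KD$, absorbing the penalties in $w_1$ and $w_2$. For a space-time matrix $X$ with spatial block $\hat X$, let
\[
\mathcal LX=|\xi|^{p-2}\operatorname{tr}\hat X+(p-2)|\xi|^{p-4}\hat X\xi\cdot\xi .
\]
This is linear and monotone in $X$. By \eqref{D},
\[
\HH(KD)=\frac{1-K^{1-p}}p|\xi|^p>0,\qquad\mathcal LZ=\Delta_p(KD)=\frac{d\,|\xi|^p}{p'KD}.
\]
The last penalty increases the time derivative of the test functions at $P$ and does not affect their spatial derivatives. So, for large $j$, Lemma \ref{viscosity} applies to the test functions that approximate the two jets. It gives
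\[
\mathcal LX_1\ge E(f_1)|\xi|^p-o(1),\qquad\mathcal LX_2\le\big(E(f_2)+C(K-1)\big)|\xi|^p+o(1),
\]
where we used that $A(f_2)\le C$ by \eqref{nondeg}. The matrix inequality now yields
\[
\alpha_1^2E(f_1)-\alpha_2^2E(f_2)\le(\alpha_1-\alpha_2)^2\Big(\frac d{p'KD}+C\eps\Big)+C\alpha_2^2(K-1)+o(1).
\]

Let $j\to\infty$, then $\eps\to0$, then $K\downarrow1$. Along subsequences, the triples $(v^*(P),v_*(P'),D(P-P'))$ converge to some $(s_1,s_2,\ell)$ with $\ell>0$. With $f_i=g(s_i)$ we have $f_1>f_2$ and
\begin{equation}\label{key}
\alpha_1^2E(f_1)-\alpha_2^2E(f_2)\le\frac{d\,(\alpha_1-\alpha_2)^2}{p'\ell}\qquad\text{for all }\alpha_1,\alpha_2\in\R .
\end{equation}
In case (a), the choice $\alpha_1=\alpha_2=1$ is a contradiction. In case (b), the choice $\alpha_i=f_i$ gives $N\ell\le d(f_1-f_2)$. But $\tilde g$ is valid, so $f_1-f_2\le\Lambda(\tilde g(s_1)-\tilde g(s_2))\le\Lambda\ell$. This contradicts $\Lambda<N/d$.
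\end{proof}

In particular, a valid gauge $g_0$ exists. Indeed, solve \eqref{gauge} with $E(f)=f$, $g(0)=0$ and $g'(0)=\eps$. The equation reads $(p-1)(\ln g')'=gg'+\frac1pb\,(g')^{p-1}$, and $b$ is locally integrable. So for small $\eps$ the solution exists on $[-1,2]$, with $\eps/2\le g'\le2\eps$.

\subsection{Gauges from self-similar profiles}\label{s:profiles}

For a real number $N>p$, set
\[
\vs=\operatorname{sign}(p-2),\qquad a=\frac1{p-1},\qquad n=\frac{N(p-1)}{N-p},
\]
\begin{equation}\label{qN}
q_N=\frac{n-1}{1-a}=p-1+\frac{p(p-1)^2}{(N-p)(p-2)}.
\end{equation}
Then $an>1$, and
\begin{equation}\label{signs}
aq_N-1=q_N-n=\frac{an-1}{1-a}\quad\text{has the sign }\vs .
\end{equation}
We study positive solutions $W(u),F(u)$ of the system
\begin{equation}\label{ode}
W'=\vs F^{-a},\qquad F'=-\vs|u|^{q-1}W^{-n}.
\end{equation}
Section \ref{s:counter} shows that it describes radial self-similar solutions of \eqref{equation} in dimension $N$, with the value $u$ as independent variable.

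For $u>0$ let $X=uF^{-a}/W$ and $Y=u^qW^{-n}/F$. Since $an\ne1$, the map $(W,F)\mapsto(X,Y)$ is a bijection of the open quadrant for each $u$. With a dot for $u\,\frac d{du}$, we have $\dot W=\vs XW$ and $\dot F=-\vs YF$, and \eqref{ode} is equivalent to
\begin{equation}\label{LV}
\dot X=X(1-\vs X+\vs aY),\qquad\dot Y=Y(q-\vs nX+\vs Y).
\end{equation}
For $q_N>0$ and $c\in\R$, define
\[
\Pi_c=WF\big(\vs(X-Y/q_N)-c\big)=\vs\big(uF^{1-a}-u^qW^{1-n}/q_N\big)-cWF .
\]
When we differentiate, the terms containing $XY$ cancel by the definition of $q_N$. We obtain the Pohozaev-type identity
\begin{equation}\label{pohozaev}
\dot\Pi_c=\vs\,WF\big((1-c)X+(c-q/q_N)Y\big).
\end{equation}

Now assume \eqref{range2}. The equation $q_N=q$ has a root $N=N^*>\max\{d,p\}$. Fix $N$ slightly below $N^*$, so that
\begin{equation}\label{choiceN}
N>\max\{d,p\},\qquad q_N>0,\qquad\vs(q_N-q)>0 .
\end{equation}
We call a solution of \eqref{ode} \emph{regular} if it is continuous and positive on $[0,\infty)$.

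\begin{lemma}\label{steep}
For every $u_0>0$ there are regular solutions with $Y(u_0)$ arbitrarily large.
\end{lemma}

\begin{proof}
Choose $c$ strictly between $1$ and $q/q_N$. By \eqref{pohozaev} and \eqref{choiceN}, $\Pi_c$ is strictly increasing. Prescribe any large value of $Y(u_0)$, and let $X(u_0)=Y(u_0)/q_N+\vs c$. Then $\Pi_c(u_0)=0$.

Let $p>2$, so that $a<1$ and $c<1$. To the right of $u_0$ we have $uF^{1-a}\ge\Pi_c>0$. So the decreasing function $F$ stays away from zero on bounded intervals, $W'$ stays bounded, and the solution extends to $[u_0,\infty)$. To the left of $u_0$, the inequality $\Pi_c<0$ and \eqref{signs} give $X<c+aY$. Hence
\[
\dot X/X>1-c>0,\qquad\dot Y/Y\ge q-nX .
\]

Let $p<2$, so that $n<1$ and $cq_N<q$. To the right of $u_0$ we have $u^qW^{1-n}\ge q_N\Pi_c>0$. So $W$ stays away from zero on bounded intervals, and again the solution extends to $[u_0,\infty)$. To the left of $u_0$ we have $Y<q_N(X+c)<nX+cq_N$. Hence
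\[
\dot Y/Y>q-cq_N>0,\qquad\dot X/X\ge1-aY .
\]

In either case, integrating the two inequalities in turn shows that $X+Y\le Cu^\eps$ to the left of $u_0$, for some $\eps>0$. Thus $\ln W$ and $\ln F$ remain bounded and have finite limits at $u=0$.
\end{proof}

A regular solution extends slightly to $u<0$. Put $u=s$ if $p>2$ and $u=1-s$ if $p<2$. By \eqref{b}, $dW/ds=F^{-a}$ and $dF/ds=-bW^{-n}/q$. Define $g(s)=-c_0W^{-p/(N-p)}$. Its derivative is a constant multiple of $(W^{-n}/F)^a$, and we choose $c_0=c_0(N,p,q)>0$ so that
\begin{equation}\label{gprime}
g'(s)^{p-1}=\frac pq\,\frac{W^{-n}}F=\frac pq\,u^{-q}Y .
\end{equation}
Logarithmic differentiation gives
\[
(p-1)\frac{g''}{g'}=-\frac nW\frac{dW}{ds}-\frac1F\frac{dF}{ds}=\frac N{p'}\frac{g'}g+\frac1p\,b\,(g')^{p-1}.
\]
So $g$ is a negative gauge with $E(f)=N/(p'f)$.

\begin{lemma}\label{sweep}
The gauge of every regular solution is valid.
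\end{lemma}

\begin{proof}
Let $i,j\in\R$ solve $i+aj=-1$ and $ni+j=-q$. For $\lambda\in(0,1]$, the pair $(\lambda^iW(\lambda u),\lambda^jF(\lambda u))$ is again a regular solution. Its gauge satisfies
\[
g_\lambda'(s)^{p-1}=\frac pq\,\lambda^q\,\frac{W(\lambda u)^{-n}}{F(\lambda u)}.
\]
For small $\lambda$ we have $g_\lambda'\le g_0'$ on $[0,1]$, so $g_\lambda$ is valid. The map $\lambda\mapsto\ln g'_\lambda$ is continuous from $(0,1]$ to $C[0,1]$, and $N/d>1$. Hence finitely many applications of Lemma \ref{twopoint}(b) lead to $\lambda=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Since $\nabla v\in L^p_{loc}$ and $\partial_tv\le0$, we have $v\in BV_{loc}(S)$. So $v$ is approximately differentiable a.e., and the spatial part of its approximate differential is $\nabla v$ \cite[Theorem 3.83]{AFP}. Let $P$ be such a point, with approximate limit $s_0\in(0,1)$ and differential $(\xi,\xi_0)$.

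Apply \eqref{valid} to the points $P+h(x,t)$ and $P$, where $t>0$. Divide by $h$ and let $h\downarrow0$. The difference quotients of $v$ converge locally in measure, so
\[
g'(s_0)\,(\xi\cdot x+\xi_0t)\le D(x,t)\qquad\text{for all }x\in\R^d,\ t>0
\]
and every valid $g$. By \eqref{gprime} and Lemmas \ref{steep} and \ref{sweep}, $g'(s_0)$ can be arbitrarily large. Thus $\xi\cdot x+\xi_0t\le0$ for all $x$, and $\xi=0$.

Also $\nabla v=0$ a.e.\ on $\{v=0\}\cup\{v=1\}$. Therefore $\nabla v=0$ a.e., and the equation shows that $v$ is constant.
\end{proof}

\subsection{Proving Theorem \ref{main}}

We claim that \eqref{reduction} holds for all normalized solutions in $Q_1$, with $\delta$ and $\sigma$ depending only on the data. Under \eqref{range1} this is Proposition \ref{sametype}. In the rest of case (ii), take $\sigma=1/2$. If no $\delta$ worked, dilations would give normalized solutions $v_j$ in $Q_j$ with $\essosc_{Q_{1/2}}v_j>1/2$. By Lemma \ref{compact} and Theorem \ref{liouville}, a subsequence converges a.e.\ to a constant. This contradicts Corollary \ref{flat}.

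Let $u$ be as in \eqref{holder}. Put $I_0=[-\omega,\omega]$ and $R_i=(\sigma\delta)^iR/2$. Suppose that $u$ takes its values in $I_i$ a.e.\ on $Q^i=Q(\Theta(I_i)R_i^p,R_i)$, as it does for $i=0$. By \eqref{normalize} and \eqref{reduction}, its values on $Q(\Theta(I_i)(\delta R_i)^p,\delta R_i)$ lie in an interval $I_{i+1}\subset I_i$ of length $\sigma|I_i|$. By \eqref{bdoubling},
\[
c\,\Theta(I_i)\le\Theta(I_{i+1})\le\sigma^{1-p}\Theta(I_i).
\]
The upper bound shows that the last cylinder contains $Q^{i+1}$, so the induction continues. The lower bound shows that $Q^i$ contains $Q(\omega^{q+1-p}r^p,r)$ for $r=\delta_1^{i+1}R$, where $\delta_1\in(0,1)$ depends on the data. Since $|I_i|=2\omega\sigma^i$, estimate \eqref{holder} follows with $\alpha=\ln\sigma/\ln\delta_1$. By translation it holds at every vertex, and local H\"older continuity follows. \qed

\section{Building discontinuous solutions}\label{s:counter}

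We now prove Theorem \ref{counter}, keeping the notation \eqref{qN}--\eqref{pohozaev}. Condition \eqref{range3} says that $N>p$, that $(p,q)$ is in the mixed range, and that $\vs(q-q_N)\ge0$. In particular $q_N>0$.

\subsection{The profile}

Let $p>2$. Then $q\ge q_N>n$, so $(1,0)$ is a saddle point of \eqref{LV}, with eigenvalues $-1$ and $q-n$. Take the branch of its unstable manifold that enters the open quadrant. As $u\to0$ we have $W\to0$ and $WF\to0$, hence $\Pi_1\to0$. By \eqref{pohozaev}, $\Pi_1\le0$, that is, $Y\ge q_N(X-1)$. Thus $\dot X/X\ge(a-1/q_N)Y>0$. It follows that $X>1$ and
\[
\dot X\ge(aq_N-1)X(X-1).
\]
So the maximal interval of existence $(0,u_1)$ is bounded. As $u\to u_1$ we must have $F\to0$, for otherwise the solution of \eqref{ode} could be continued.

Let $p<2$. Then $aq<1$, so $(0,q)$ is a saddle point, with eigenvalues $1-aq$ and $-q$. Along its unstable branch in the open quadrant, $F\to0$ and $WF\to0$ as $u\to0$. With $c=q/q_N\le1$, identity \eqref{pohozaev} gives $\Pi_c\le0$, that is, $Y\le q+q_NX$. Thus $\dot Y/Y\ge(n-q_N)X>0$. It follows that $Y>q$ and
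\[
\dot Y\ge(n/q_N-1)Y(Y-q).
\]
Again the maximal interval $(0,u_1)$ is bounded, and this time $W\to0$ as $u\to u_1$.

In both cases $W$ is strictly monotone. It tends to zero at one end of $(0,u_1)$, and $F$ tends to zero at the other. Let $\vartheta=(N-p)/(p-1)$. Then $r=W^{-1/\vartheta}$ maps $(0,u_1)$ onto an interval $(r_0,\infty)$ with $r_0\ge0$. Let $V(r)$ be its inverse, extended continuously by a constant to $[0,r_0]$. By \eqref{ode}, for $r>r_0$,
\begin{equation}\label{radial}
\begin{gathered}
r^{N-1}|V'|^{p-2}V'=-\vs\,\vartheta^{p-1}F(V),\\
\big(r^{N-1}|V'|^{p-2}V'\big)'=\vartheta^{p-1}r^NV^{q-1}V'.
\end{gathered}
\end{equation}
The flux in the first line is monotone and tends to zero as $r\downarrow r_0$. So it is locally absolutely continuous on $[0,\infty)$ and vanishes on $[0,r_0]$. The same formula shows that $\int_0^Rr^{N-1}|V'|^p\,dr<\infty$ for every $R$.

\subsection{Proving Theorem \ref{counter}}

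Let $c_*=p\vartheta^{p-1}/q$, and define
\[
u(x,t)=V\big(|x|(-c_*t)^{-1/p}\big)\quad\text{for }t<0,\qquad u(x,t)=V(\infty)\quad\text{for }t\ge0 .
\]
By \eqref{radial} and the properties of the flux, $u$ is a bounded weak solution in $S$ for the measure $|x|^{N-d}dx$. The energy estimate \eqref{energy} shows that $|\nabla u|^p$ is integrable on $Q_R$ for every $R$. Moreover, $u(x,t)\to V(\infty)$ as $t\uparrow0$ for every $x\ne0$. By dominated convergence no term appears at $t=0$ in the weak formulation, so $u$ is a weak solution in $\R^d\times\R$. Finally, the similarity variable takes every positive value in each $Q_r$. Hence $\essosc_{Q_r}u=u_1$ for all $r>0$. \qed

\begin{remark}
When $N=d$ and equality holds in \eqref{range3}, explicit examples were found in \cite{CHKL}. For instance, for $d=9$, $p=3$ and $q=4$, the construction above gives, up to scaling, $u=27|t|/(27|t|+|x|^3)$ for $t<0$.
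\end{remark}

\end{document}
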